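\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage{parskip}
\titleformat*{\section}{\scshape\filcenter}
\titlelabel{\thetitle.\hspace{.25cm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{\Large\textbf{DEGREE OF IRRATIONALITY AND POLARIZATIONS OF ABELIAN VARIETIES}}
\author{Claude}
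\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The \textit{degree of irrationality} of a complex projective variety $X$ of dimension $g$ is
\[ \irr(X)=\min\{\deg h \mid h\colon X\dashrightarrow \P^g \text{ dominant}\}. \]
Chen \cite{Chen19} discovered that $\irr(A)\le 4$ for an abelian surface $A$ of Picard number one, however large the degree of its polarization. This disproved a conjecture of \cite{BDELU17}. Chen and Stapleton \cite{CS20} removed the assumption on the Picard number. After the work of \cite{TY95}, \cite{Martin22} and \cite{Moretti}, Huang, Jiang and Yang \cite{HJY26} determined which abelian surfaces have $\irr(A)=3$ and which have $\irr(A)=4$. The aim of this paper is to find out what becomes of Chen's bound in arbitrary dimension.

Let $A$ be an abelian variety of dimension $g$. Write $\delta(A)$ for the least degree of an isogeny from $A$ onto a product of abelian surfaces and principally polarized abelian varieties. Twice a principal polarization is base point free, so the bound for surfaces gives
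\begin{equation}\label{eq:upper}
\irr(A)\le 2^g g!\cdot\delta(A).
\end{equation}
Our main result goes in the opposite direction, and it applies to every abelian variety.

\begin{thm}\label{thm:MT}
For each $g\ge1$ there is a constant $C=C(g)$ such that every abelian variety $A$ of dimension $g$ admits an isogeny
\[ A\longrightarrow S\times A' \quad\text{of degree at most}\quad \irr(A)^C, \]
where $S$ is either an abelian surface or a nonzero principally polarized abelian variety.
\end{thm}

If $A$ is simple or $g\le3$, then $\dim A'\le2$. In these cases we obtain $\irr(A)$ up to polynomial equivalence:

\begin{cor}\label{cor:main}
Let $A$ be a simple abelian variety of any dimension $g$, or any abelian variety of dimension $g\le3$. Then
\[ \delta(A)^{1/C}\le \irr(A)\le 2^g g!\cdot \delta(A). \]
In particular, if $g\ge3$ and $\NS(A)=\Z[L]$ with $L$ ample and $h^0(L)=d$, then
\[ d^{1/C}\le\irr(A)\le 2^g g!\cdot d. \]
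\end{cor}

Thus, under the hypothesis of Chen's theorem, the degree of irrationality grows polynomially with the polarization in every dimension $g\ge3$. In dimension two, Chen's maps factor through the Kummer surface. We show that this is forced, for degrees far beyond $4$.

\begin{thm}\label{thm:surf}
There is a constant $C$ with the following property. Let $A$ be an abelian surface with $\NS(A)=\Z[L]$, where $L$ has type $(1,d)$. Then every dominant rational map $A\dashrightarrow\P^2$ of degree less than $d^{1/C}$ is invariant under an involution $x\mapsto a-x$.
\end{thm}

We do not determine the best exponents. We also leave open whether the lower bound in Corollary~\ref{cor:main} holds for all non-simple $A$ of dimension at least four. The obstacle is that our proof gives no bound on $\irr(A')$, so Theorem~\ref{thm:MT} cannot simply be iterated.

In dimension $g$, Alzati and Pirola \cite{AP92} proved that $\irr(A)\ge g+1$. Colombo, Martin, Naranjo and Pirola \cite{CMNP22} raised this to $(3g+1)/2$ for very general $A$ with $g\ge3$, and pointed out the problem of the dependence on the polarization. Upper bounds for Jacobians and Prym varieties are given in \cite{MR26}.

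For the proof, we factor a given map into steps $X\dashrightarrow Y$ with no intermediate field. As in \cite{Martin22}, we study the correspondence $X\times_YX$. If the step is heavily ramified, then a divisor on $X\times X$ has nearly the same multiplicity along all the components of this correspondence. This estimate is modeled on Dyson's lemma \cite{Dyson47}, \cite{Vojta89}. Comparing it with a count of jets along the diagonal bounds the ramification.\footnote{Jets along the diagonal are used for a different purpose, on $K$-trivial varieties, in \cite{Xu26}.} Applied to the first step that is not a quotient by a finite group, the bound yields a fibration of $A$ by curves of small degree, and then a principally polarized factor. The argument needs the preceding quotient to have terminal singularities. Kummer surfaces do not, and this is how abelian surfaces enter Theorem~\ref{thm:MT}.

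\section{Set-up}\label{SU}

We work over $\C$. The letter $g$ denotes the dimension and $n$ the degree of the map under discussion. We write $a\lesssim b$ if $a\le(2n)^Cb$ for a constant $C$ depending only on $g$. For $\Q$-divisors, $P'\preceq P$ means that $P-P'$ is pseudoeffective. If $P,P'$ are nef and $P$ is big, then Siu's inequality \cite[Theorem 2.2.15]{Laz04} gives
\begin{equation}\label{eq:siu}
P'\cdot P^{g-1}\le\Lambda P^g \quad\Longrightarrow\quad P'\preceq g\Lambda P.
\end{equation}
The Seshadri constant of a nef $\Q$-divisor $P$ at a very general point is denoted by $\eps(P)$. The integer $k$ is always large and sufficiently divisible, and $o(1)$ refers to $k\to\infty$.

In \S\ref{SU} and \S\ref{DB}, $f\colon X\to Y$ is a generically finite morphism of degree $n\ge2$ between smooth projective varieties of dimension $g\ge2$. We assume that $f$ is \textit{primitive}: no field lies strictly between $\C(Y)$ and $\C(X)$. We replace $X$ and $Y$ by higher smooth models when convenient, and we usually omit pullbacks from the notation. Let $R\sim K_X-K_Y$ be the ramification divisor.

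Let $\pi\colon W\to Y$ be the normalization of $Y$ in the Galois closure of $f$. The Galois group $\Gamma$ permutes the $n$ maps $p_1,\dots,p_n\colon W\dashrightarrow X$ over $Y$ primitively. Let $Z_j\subset X\times X$ be the closure of the image of $(p_1,p_j)$. Up to repetition, these are the components of $X\times_YX$ that dominate $Y$, and $Z_1$ is the diagonal.

A semiample $\Q$-divisor $Q$ on $X$ has a \textit{norm} on a higher model of $Y$. Indeed, if $X_Q$ is the ample model of $Q$, the fibers of $f$ define a map $Y\dashrightarrow\Sym^nX_Q$. Resolving it gives a semiample $\Q$-divisor $\Nm(Q)$ whose pullback to a high model of $W$ is $\sum_jp_j^*Q$. Thus $\Nm(Q)\equiv f_*Q$, and $\Nm(Q)-Q$ is nef on $X$. This construction does not use primitivity.

Call a $\Q$-divisor $N$ on $Y$ \textit{admissible} if it is semiample and $\eps(N)>g+1$. Fix such an $N$. Then $kN$ separates $(g+1)k$-jets at a general point, by \cite[Theorem 5.1.17]{Laz04} applied to the ample model of $N$. The determinant of this bundle of jets is a positive multiple of $K_Y+N$. Hence $K_Y+N$ is $\Q$-effective, and $K_Y+2N$ and $K_X+2N$ are big.

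We may represent $2N$ by a smooth divisor with a small coefficient. The resulting klt pairs have log canonical models \cite{BCHM10}. So, on all sufficiently high models,
\begin{equation}\label{eq:zar}
K_Y+2N\sim_\Q H+F_Y,\qquad K_X+2N\sim_\Q D+F_X,\qquad F_Y\cdot H^{g-1}=F_X\cdot D^{g-1}=0,
\end{equation}
where $H$ and $D$ are semiample and big, and $kF_Y$ and $kF_X$ are the fixed parts of the $k$-th multiples of the left-hand sides. Since $K_Y+2N$ is the sum of the semiample divisor $N$ and a $\Q$-effective divisor, $H-N$ is $\Q$-effective. In particular, $kH$ separates $k$-jets at a general point. In the same way $D-H$ is $\Q$-effective.

For a divisor $\Xi$ on $Y$, $X$ or $W$, put
\[ \deg\Xi=\frac{\Xi\cdot H^{g-1}}{H^g}, \qquad\text{and set}\qquad r=\deg R, \]
where both intersection numbers are computed on the variety carrying $\Xi$. Degrees are preserved by pullback, and $r$ does not depend on the models. By \eqref{eq:zar},
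\begin{equation}\label{eq:degs}
\deg(K_Y+2N)=1 \qquad\text{and}\qquad \deg N\le1\le\deg D\le r+1.
\end{equation}

In the next two lemmas, $V$ is $X$ or $Y$, and $M=K_V+2N$.

\begin{lem}\label{lem:slope}
If $P$ is nef, every nonzero subsheaf of $\Sym^i\Omega_V$ has slope at most $iM\cdot P^{g-1}$ with respect to $P^{g-1}$.
\end{lem}

\begin{proof}
Let $\Delta\sim_\Q2N$ be a smooth divisor with a small coefficient. Since $K_V+\Delta$ is pseudoeffective, a theorem of Campana and P\u{a}un \cite[Theorem 1.3]{CP19} says that every quotient of the orbifold cotangent bundle of $(V,\Delta)$ has nonnegative degree on every movable class of $V$. This bundle, defined on an adapted cover, contains the pullback of $\Omega_V$ and has determinant $M$. So every subsheaf of $\Omega_V$ has degree, and hence slope, at most $M\cdot P^{g-1}$. For $P$ ample we conclude from $\mu_{\max}(\Sym^i\Omega_V)=i\mu_{\max}(\Omega_V)$. The nef case follows by continuity.
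\end{proof}

This leads to an estimate of Le Potier--Simpson type.

\begin{lem}\label{lem:h0}
Fix $a>0$. Let $L$ be a divisor and $i\ge0$ an integer with $iM+L\preceq akM$. Then every subsheaf $\mathcal F\subset\Sym^i\Omega_V(L)$ satisfies
\[ h^0(\mathcal F)\le(1+o(1))\cdot\rk\mathcal F\cdot\frac{(ak)^g\vol(M)}{g!}, \]
uniformly in $i$, $L$ and $\mathcal F$.
\end{lem}

\begin{proof}
Let $P$ be very ample. After replacing $P$ by a multiple, the Harder--Narasimhan filtration of $\Omega_V$ restricts to that of $\Omega_V|_C$ for a general complete intersection curve $C$ of members of $|P|$ \cite{Flenner84}. By Lemma~\ref{lem:slope},
\[ \mu_{\max}\big(\Sym^i\Omega_V(L)|_C\big)\le akM\cdot P^{g-1}. \]
Take a general finite map $\varphi\colon V\to\P^g$ defined by $|P|$, a general point $y\in\P^g$, and $\ell=\lfloor akM\cdot P^{g-1}/P^g\rfloor$. A section of $\mathcal F$ that vanishes to order greater than $\ell$ at the $P^g$ points of $\varphi^{-1}(y)$ vanishes on the preimage of a general line through $y$. It is therefore zero. Hence
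\[ h^0(\mathcal F)\le\rk\mathcal F\cdot P^g\binom{\ell+g}{g}=(1+o(1))\cdot\rk\mathcal F\cdot\frac{(ak)^g}{g!}\cdot\frac{(M\cdot P^{g-1})^g}{(P^g)^{g-1}}. \]
By \eqref{eq:zar}, the last factor tends to $\vol(M)$ as the ray of $P$ tends to that of $H$, respectively $D$.
\end{proof}

\section{Degree bounds}\label{DB}

We keep the notation of \S\ref{SU}. The first step is the variant of Dyson's lemma mentioned in the introduction.

\begin{lem}\label{lem:dyson}
Let $F$ be a nonzero section of a line bundle $L\boxtimes L'$ on $X\times X$. Let $m_j$ be its multiplicity along $Z_j$, and let $m=\min_jm_j$. If $r\ge n^3$, then
\[ m_1\le m+\frac{2n^3}{r}\,(m+\deg L+\deg L'). \]
\end{lem}

\begin{proof}
Let $w$ be a general point of a prime divisor $E\subset W$, and fix $j$. There are local coordinates $(y,z)$ on $Y$ at $\pi(w)$, $(t,z)$ on $X$ at $p_j(w)$, and $(\tau,z)$ on $W$ at $w$, with $z\in\C^{g-1}$, such that $y=t^e$ and $y=\tau^{eu}$. Let $I$ be the set of indices $l$ with $p_l(w)=p_j(w)$. For $l\in I$, the map $p_l$ is given by $t=\zeta_l\tau^u$, and $\zeta_l$ runs through the $e$-th roots of unity.

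Define a divisor $R_{jl}$ on $W$ by giving $E$ the coefficient $u$ if $l\in I\setminus\{j\}$, and $0$ otherwise. Then $R_{jl}=R_{lj}$, the group $\Gamma$ permutes these divisors according to its action on the indices, and $\sum_lR_{jl}=p_j^*R$. So the numbers $w_{jl}=\deg R_{jl}\ge0$ are symmetric and $\Gamma$-invariant, and $\sum_lw_{jl}=r$.

The leading term of $F(p_1(\cdot),x')$ at $x'=p_j(\cdot)$ is a nonzero rational section $\Phi_j$ of
\[ p_1^*L\otimes p_j^*L'\otimes\pi^*\Sym^{m_j}\Omega_Y. \]
We bound its order along $E$. For $c\in\C^{g-1}$, consider the holomorphic function
\[ G(\tau,z,t)=F\big(p_1(\tau,z),\ (t,\,z+c(t^e-\tau^{eu}))\big). \]
It is divisible by $\prod_{l\in I}(t-\zeta_l\tau^u)^{m_l}$. The value of $\Phi_j$ on the tangent vector $\partial_y+c\cdot\partial_z$ is the value of $G/(t^e-\tau^{eu})^{m_j}$ at $t=\zeta_j\tau^u$. It therefore has order at least $u\sum_{l\in I}(m_l-m_j)$ in $\tau$. Since $c$ is arbitrary, the divisor of $\Phi_j$ is at least $\sum_l(m_l-m_j)R_{jl}$.

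Multiplying the $\Gamma$-conjugates of $\Phi_j$ now gives a nonzero map
\[ \O_Y\Big(\pi_*\Big(\sum_l(m_l-m_j)R_{jl}-p_1^*L-p_j^*L'\Big)\Big)\longrightarrow\Sym^{m_j|\Gamma|}\Omega_Y. \]
Put $b=\deg L+\deg L'\ge0$. Lemma~\ref{lem:slope} with $P=H$, together with \eqref{eq:degs}, shows that
\begin{equation}\label{eq:lap}
\sum_lw_{jl}(m_l-m_j)\le b+m_j \qquad\text{for all } j.
\end{equation}

Join $j$ and $l$ by an edge if $w_{jl}\ge r/n$. This graph is $\Gamma$-invariant and has an edge, so it is connected by primitivity. List the multiplicities as $m_{(1)}\le\dots\le m_{(n)}$, and for $i<n$ sum \eqref{eq:lap} over the first $i$ indices in this order. The terms with both indices in this set cancel. The remaining terms are nonnegative, and one of them comes from an edge. Thus
\[ \frac rn\,(m_{(i+1)}-m_{(i)})\le n(b+m_{(i)}). \]
It follows that $b+m_{(n)}\le(1+n^2/r)^n(b+m)\le(1+2n^3/r)(b+m)$.
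\end{proof}

We apply the lemma twice. The first application shows that $D$ dominates its conjugates when $r$ is large.

\begin{prop}\label{prop:norm}
If $r\ge n^3$, then $\Nm(D)\cdot D^{g-1}\lesssim D^g$ on $X$.
\end{prop}

\begin{proof}
Let $V=H^0(Y,kH)$, and filter $V\otimes V$ by the multiplicity along the diagonal of $Y\times Y$. The $i$-th graded piece $\mathrm{gr}^i$ is a space of sections of $\Sym^i\Omega_Y(2kH)$. Let $\rho_i$ be the rank of the subsheaf that it generates. For $i\le k$, Lemma~\ref{lem:h0} with $a=3$ gives
\[ \dim\mathrm{gr}^i\le(1+o(1))\,3^g\rho_i\dim V. \]
On the other hand, choose $V'\subset V$ mapping isomorphically onto the $k$-jets at a general point. Every nonzero element of $V\otimes V'$ has multiplicity at most $k$ along the diagonal, so $\sum_{i\le k}\dim\mathrm{gr}^i\ge\binom{k+g}{g}\dim V$. Hence
\[ \rho:=\sum_{i\le k}\rho_i\ge(1-o(1))\frac{k^g}{3^gg!}. \]
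Choose $\sigma_1,\dots,\sigma_\rho\in V\otimes V$, of multiplicity at most $k$ along the diagonal, whose leading terms are linearly independent over $\C(Y)$.

Fix $j$, and let $D_1,D_2$ be the two pullbacks of $D$ to $X\times X$. The morphism defined by $k(D_1+D_2)$ is birational on $Z_j$. So there is a subspace $U\subset H^0(X\times X,k(D_1+D_2))$ that restricts injectively to $Z_j$ and has dimension
\[ (1-o(1))\frac{k^g}{g!}\,(D_1+D_2)^g\cdot Z_j. \]
For $u_1,\dots,u_\rho\in U$, not all zero, form the section $F=\sum_a u_a\sigma_a$ of $L\boxtimes L$, where $L=k(D+H)$. At the generic point of $Z_j$, the map $f\times f$ is \'etale and each nonzero $u_a$ is a unit. The leading terms of the $\sigma_a$ remain independent over $\C(Z_j)$. Hence $F\ne0$ and $m_j\le k$.

Since $\deg L\le k(r+2)$, Lemma~\ref{lem:dyson} gives $m_1\le sk$ with $s=6n^3$. Filtering by the multiplicity along the diagonal of $X\times X$, and using Lemma~\ref{lem:h0} with $a=s+4$, we obtain
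\[ \rho\dim U\le\sum_{i\le sk}h^0\big(\Sym^i\Omega_X(2L)\big)\le(1+o(1))\frac{(sk)^g}{g!}\cdot\frac{((s+4)k)^gD^g}{g!}. \]
Therefore $(D_1+D_2)^g\cdot Z_j\le(3s(s+4))^gD^g$. This proves the proposition, because $\Nm(D)\cdot D^{g-1}$ is the sum of the numbers $D_1^{g-1}\cdot D_2\cdot Z_j$ over the distinct $Z_j$.
\end{proof}

The second application shows that the ramification cannot be concentrated in the fixed part $F_X$.

\begin{prop}\label{prop:ram}
One has $r\lesssim\deg D$.
\end{prop}

\begin{proof}
Put $\theta=1/(10g)$, and suppose that $r\ge6n^3\theta^{-2}\deg D$. The sections of $\theta kN$ on $X$ separate $\theta k$-jets simultaneously at the $n$ points of a general fiber of $f$. To see this, multiply sections pulled back from $Y$ by fixed sections of a multiple of $N$ that separate these points. Choose $V'\subset H^0(X,\theta kN)$ mapping isomorphically onto these jets, so that $\dim V'=n\binom{\theta k+g}{g}$.

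Every nonzero $F\in H^0(X,kD)\otimes V'$ has $\min_jm_j\le\theta k$. By Lemma~\ref{lem:dyson} and \eqref{eq:degs},
\[ m_1\le\theta k+\frac{2n^3}{r}(\deg D+2\theta)k\le\theta(1+\theta)k. \]
We again filter by the multiplicity along the diagonal. Lemma~\ref{lem:h0} with $a=1+3\theta$ gives
\[ \frac{k^gD^g}{g!}\cdot n\,\frac{(\theta k)^g}{g!}\le(1+o(1))\frac{(\theta(1+\theta)k)^g}{g!}\cdot\frac{((1+3\theta)k)^gD^g}{g!}. \]
Hence $n\le(1+\theta)^g(1+3\theta)^g\le\exp(2/5)<2$, a contradiction.
\end{proof}

Combining the two propositions, we can choose $N$ so that $r$ is small.

\begin{thm}\label{thm:key}
Let $N_0$ be admissible. After passing to higher models, there is an admissible $N$ whose associated $H$ and $r$ satisfy
\[ r\lesssim1 \qquad\text{and}\qquad H\preceq\Lambda(K_X+2N_0) \]
for some $\Lambda\lesssim1$. The bounds do not depend on $N_0$.
\end{thm}

\begin{proof}
Let $D_0$ and $r_0$ be associated with $N_0$. If $r_0<n^3$, take $N=N_0$. Otherwise take $N=N_0+\Nm(D_0)$, which is admissible. By \eqref{eq:zar} and Proposition~\ref{prop:norm},
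\[ D\cdot D_0^{g-1}\le(K_X+2N)\cdot D_0^{g-1}=D_0^g+2\Nm(D_0)\cdot D_0^{g-1}\lesssim D_0^g. \]
So $D\preceq\Lambda D_0$ with $\Lambda\lesssim1$, by \eqref{eq:siu}. This gives $H\preceq D\preceq\Lambda(K_X+2N_0)$. Since $D_0\preceq N$, it also gives $\deg D\le\Lambda\deg N\le\Lambda$. Now apply Proposition~\ref{prop:ram}.
\end{proof}

\section{Abelian varieties}

Let $A$ be an abelian variety of dimension $g$, and let $h\colon A\dashrightarrow Y$ be a dominant, generically finite map of degree $n$. We say that $S$ is a \textit{factor} of $A$ if there is an isogeny $A\to S\times A'$ of degree $\lesssim1$. An isogeny of degree $m$ can be reversed by one of degree $m^{2g-1}$, so the direction does not matter. A factor of a factor is a factor.

An automorphism of finite order of the variety $A$ has a linear part with eigenvalues $\exp(2\pi\sqrt{-1}\,a_j)$, where $0\le a_j<1$. Its \textit{age} is $\sum a_j$. A finite group $G$ of automorphisms is \textit{terminal} if every element other than the identity that has a fixed point has age greater than $1$. In this case $A\to A/G$ is unramified in codimension one and $|G|K_{A/G}\sim0$. Moreover $A/G$ has terminal singularities, by the Reid--Tai criterion.

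We call $h$ a \textit{quotient map} if it is birationally a composition $A\to A_1\to A_1/G$, where $A\to A_1$ is an isogeny and $G$ is a finite group of automorphisms. It is a \textit{terminal quotient map} if $G$ can be chosen terminal.

Let $\beta\subset A$ be the reduced branch divisor of the normalization of $A$ in the Galois closure of $h$. If $\beta=0$, then $h$ is a quotient map. Indeed, this normalization is then \'etale over $A$, so it is an abelian variety. The Galois group acts on it biregularly, and we take $A_1$ to be its quotient by the subgroup of translations.

Groups that are not terminal are easy to deal with (compare \cite{KL09}).

\begin{lem}\label{lem:age}
If $A$ has a finite group of automorphisms that is not terminal, then $A$ has a factor that is an abelian surface or a nonzero principally polarized abelian variety.
\end{lem}

\begin{proof}
There is a group automorphism $\sigma\ne1$ of finite order and of age at most $1$. Let $A_m$ be the abelian subvariety on which the eigenvalues of $\sigma$ have order exactly $m$. There are only finitely many conjugacy classes of elements of finite order in $\mathrm{GL}_{2g}(\Z)$. So the isogeny $\prod A_m\to A$ has degree bounded in terms of $g$.

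Choose $m>1$ with $A_m\ne0$. If $\dim A_m\le2$, we are done. Otherwise no two eigenvalues of $\sigma$ on $T_0A_m$ are complex conjugate, because such a pair would already contribute $1$ to the age. Then $T_0A_m\subset H_1(A_m,\C)$ is a sum of full eigenspaces of $\sigma$. This leaves finitely many possibilities for $A_m$, and each is isogenous to a principally polarized abelian variety.
\end{proof}

We now bring in the results of \S\ref{DB}.

\begin{prop}\label{prop:curves}
Assume that $g\ge2$ and that $h$ factors as $A\to A/G\dashrightarrow Y$, where $G$ is terminal and the second map is primitive of degree at least $2$. If $\beta$ is ample, then $A$ is birational to a subvariety of a projective space that is covered by curves of degree $\lesssim1$.
\end{prop}

\begin{proof}
Take smooth models $\tilde A\to X\xrightarrow{f}Y$ of these maps, with $\tilde A$ dominating $A$ and $X$ dominating $A/G$, such that the strict transform $\tilde\beta$ of $\beta$ is smooth. The divisor $K_{\tilde A}+\frac12\tilde\beta$ is big, since it is effective and has the same support as the union of the total transform of $\beta$ and the exceptional locus. By effective birationality \cite[Theorem 1.3]{HMX14}, there is an even integer $m$, depending only on $g$, such that $|m(K_{\tilde A}+\frac12\tilde\beta)|$ defines a birational map. The pair $(\tilde A,\frac12\tilde\beta)$ is canonical, so this space of sections is the same on all higher models. We may assume that the moving part $Q$ is free. Then
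\begin{equation}\label{eq:Q}
Q\preceq m\big(K_{\tilde A}+\tfrac12\tilde\beta\big)
\end{equation}
on every higher model. Let $N_Q$ be the norm of $Q$ with respect to $h$. We claim that $\eps(N_Q)\lesssim1$.

Let $\eta$ be a rational number with $\eta\,\eps(N_Q)>g+1$, and apply Theorem~\ref{thm:key} to $f$ and $N_0=\eta N_Q$. Define degrees on $\tilde A$ by means of $H$, as in \S\ref{SU}. We have $\deg R\lesssim1$ and $\deg K_Y\le1$, so $\deg K_X\lesssim1$. Let $E$ be the reduced exceptional divisor of $X\to A/G$. Since $G$ is terminal, all discrepancies are at least $1/|G|$. Hence
\[ \deg E\le|G|\deg K_X\lesssim1. \]
Let $B\subset Y$ be the sum of the prime divisors over which $\C(A)/\C(Y)$ ramifies. As $A\to A/G$ is unramified in codimension one, $B\le f_*(R+E)$, and so $\deg B\lesssim1$. Apart from components contracted by $h$, which have degree zero, both $\tilde\beta$ and the ramification divisor of $\tilde A\to Y$ are at most $h^*B$. Thus $\deg\tilde\beta\lesssim1$ and $\deg K_{\tilde A}\lesssim1$. By \eqref{eq:Q}, $\deg N_Q=n\deg Q\lesssim1$.

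Now \eqref{eq:siu} and Theorem~\ref{thm:key} give
\[ N_Q\preceq\Lambda'(K_X+2\eta N_Q), \]
with $\Lambda'\lesssim1$ independent of $\eta$. Since $N_Q$ is big and $K_X$ is not, we must have $2\eta\Lambda'\ge1$. Hence $\eps(N_Q)\le2(g+1)\Lambda'$, which proves the claim.

Because $N_Q-Q$ is nef on $\tilde A$, pulling back curves from $Y$ shows that $\eps(Q)\le n\,\eps(N_Q)\lesssim1$. By \cite[Theorem 3.1]{EKL95}, if $Q^s\cdot V\ge(s\alpha)^s$ for all $s\ge1$ and all $s$-dimensional subvarieties $V$ not contained in a fixed countable union of proper subvarieties, then $\eps(Q)\ge\alpha$. So the image of $\tilde A$ under $|Q|$ is covered by subvarieties of positive dimension and degree $\lesssim1$. Their linear sections give the required curves.
\end{proof}

The next lemma turns a covering family into a fibration. Its proof is the method of chains and differentiation from \cite{Nadel91}, \cite{KMM92} and \cite{EKL95}.

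\begin{lem}\label{lem:fib}
Let $X$ be a $g$-dimensional subvariety of a projective space that is covered by curves of degree at most $e$. Then there is a dominant rational map $X\dashrightarrow T$ whose general fiber is an irreducible curve of degree at most $(ge)^g$.
\end{lem}

\begin{proof}
Choose a smooth projective family of connected curves $\mathcal C\to T_0$ over a smooth variety of dimension $g-1$, with a dominant morphism $\nu\colon\mathcal C\to X$ such that $\nu^*\O(1)$ has degree at most $e$ on the fibers. Let $X^\circ\subset X$ be a smooth dense open set over which $\nu$ is finite and \'etale. Call an irreducible subvariety $V$ that meets $X^\circ$ \textit{saturated} if it contains every curve $\nu(\mathcal C_t)$ that meets $V\cap X^\circ$.

Every component of $\nu^{-1}(V\cap X^\circ)$ dominates $V$. If $V$ is not saturated, the curves through a suitable component therefore sweep out an irreducible variety of dimension $\dim V+1$ containing $V$. Starting from $x\in X^\circ$, we obtain a chain
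\[ \{x\}=V_0\subset V_1\subset\dots\subset V_s=V(x), \qquad 1\le s\le g, \]
with $V(x)$ saturated. By construction, $V(x)$ is the smallest saturated variety containing $x$.

Call $x$ \textit{generic} if it is generic over a fixed countable algebraically closed field $K$ of definition of the data. Since $V(x)$ is canonical, it is defined over $K(x)$. So for generic $x$, the assignment $x\mapsto V(x)$ is given by a rational map to a Chow variety, and $s$ is constant. If $x'\in V(x)$ is also generic, then $V(x')\subset V(x)$, and hence $V(x')=V(x)$. Thus $V=V(x)$ is the closure of the fiber of this map through $x$. In particular, $V$ is smooth at the generic points of $X$ that it contains, and hence at a general point of each $V_i$.

Let $\sigma$ be a nonzero section of $\O_V(k)$. We claim that
\[ \mult_{V_i}\sigma\le\mult_{V_{i+1}}\sigma+ke. \]
Let $z\in\mathcal C_t$ be a general point of the component used to construct $V_{i+1}$. Near $z$, the set $\nu^{-1}(V)$ is smooth and is a union of fibers. So it is the preimage of a smooth germ $T_V\subset T_0$ at $t$. On the family over $T_V$, the section $\nu^*\sigma$ has multiplicity $u=\mult_{V_{i+1}}\sigma$ along $\mathcal C_t$. Some derivative of order $u$ in the directions of $T_V$ then defines a nonzero section of $\nu^*\O(k)$ on $\mathcal C_t$. This section vanishes at $z$ to order at least $\mult_{V_i}\sigma-u$, which proves the claim.

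It follows that $\mult_x\sigma\le ske$ for all $\sigma$, so $\deg V\le(se)^s$. Finally, combine the map $x\mapsto V(x)$ with a general linear projection $X\dashrightarrow\P^{s-1}$, and take the Stein factorization on a smooth model.
\end{proof}

We will use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph86} (see also \cite{Nak07}), obtained by applying it to a large multiple of the divisor. \textit{If an ample class $\Theta\in\NS(A)_\Q$ is represented by an effective $\Q$-divisor with a point of multiplicity at least $1$, then there is an abelian subvariety $S'\ne A$ with}
\begin{equation}\label{eq:phil}
\chi(\Theta|_{S'})\le c(g)\,\chi(\Theta).
\end{equation}
Here $\chi(\Theta)=\Theta^g/g!$, and $\chi=1$ on the zero abelian variety.

\begin{prop}\label{prop:factor}
Suppose that $A$ is birational to a subvariety of a projective space that is covered by curves of degree $\lesssim1$. Then $A$ has a nonzero principally polarized factor.
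\end{prop}

\begin{proof}
By Lemma~\ref{lem:fib}, there are a smooth model $\tilde A\to A$, a divisor $Q$ on $\tilde A$, and a morphism $\tilde A\to T$ whose general fiber $C$ is a connected curve of genus $\gamma\lesssim1$ with $0<e=Q\cdot C\lesssim1$. Let $S\ne0$ be the abelian subvariety generated by the differences of points of $C$. It does not depend on the general fiber.

For general $x\in A$, let $\varphi(x)$ be the sum in $A$ of the divisor cut by $Q$ on the fiber through $x$. The rational map $x\mapsto ex-\varphi(x)$ takes values in $S$, so it is a translate of a homomorphism $\psi\colon A\to S$. Since $\varphi$ is constant on the fibers, $\psi|_S$ is multiplication by $e$. Thus $S$ is a factor of $A$. Restricting the fibration to a general coset of $S$, we may assume that $A=S$. We may also assume that $g\ge2$.

Pull back a general very ample divisor from $T$ to $\tilde A$, and let $L$ be its image in $A$. Let $\mu$ be the maximal multiplicity of $L$ at a point. Write $K_{\tilde A}=\sum a_iE_i$ with $E_i$ exceptional, and let $b_i$ be the coefficient of $E_i$ in the total transform of $L$. The pair $(A,\frac1\mu L)$ is log canonical \cite[Proposition 9.5.13]{Laz04}, so $b_i\le\mu(a_i+1)\le2\mu a_i$. The strict transform of $L$ is disjoint from $C$. Hence
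\[ L\cdot C=\sum b_i\,E_i\cdot C\le2\mu\,K_{\tilde A}\cdot C\le4\mu\gamma. \]

Let $\hat L$ be the polarization on the dual variety $\hat A$ induced by the finite map $\hat A\to J(C)$. Let $\Theta$ be the rational ample class on $A$ with $\phi_\Theta=\phi_{\hat L}^{-1}$. The Hermitian form of $\hat L$ is given by integration over $C$, so $L\cdot C$ is the sum of the eigenvalues of the Hermitian form of $L$ relative to that of $\Theta$. These eigenvalues are nonnegative. Therefore $8\gamma\Theta-\frac1\mu L$ is ample, and \eqref{eq:phil} applies to $8\gamma\Theta$. We obtain $S'\ne A$ with $\chi(\Theta|_{S'})\lesssim\chi(\Theta)$.

Let $B\subset\hat A$ be the dual of $A/S'$, which is nonzero. The alternating forms of $\hat L$ and $\Theta$ are inverse to each other up to sign, and $H_1(B,\Z)$ is the annihilator of $H_1(S',\Z)$. By Jacobi's identity for complementary minors,
\[ \chi(\hat L|_B)=\frac{\chi(\Theta|_{S'})}{\chi(\Theta)}\lesssim1. \]
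The composition of $\phi_{\hat L}|_B\colon B\to A$ with $A\to A/S'=\hat B$ is the isogeny attached to $\hat L|_B$. So $B\times S'\to A$ is an isogeny of degree $\chi(\hat L|_B)^2$, and $B$ is a factor of $A$. Finally, $B$ has an isogeny of degree $\chi(\hat L|_B)$ onto a principally polarized abelian variety.
\end{proof}

We can now prove a statement about maps to an arbitrary target.

\begin{thm}\label{thm:general}
If $h\colon A\dashrightarrow Y$ is not a terminal quotient map, then $A$ has a factor that is an abelian surface or a nonzero principally polarized abelian variety.
\end{thm}

\begin{proof}
We argue by induction on $g$, the case $g=1$ being trivial. Take a maximal chain of fields from $\C(A)$ down to $\C(Y)$. Replace $Y$ by the first member that does not give a terminal quotient map. The preceding member has the form $A_1/G$ with $G$ terminal, and we replace $A$ by $A_1$. Then $h$ factors as in Proposition~\ref{prop:curves}, and it is still not a terminal quotient map.

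If $h$ is a quotient map, we apply Lemma~\ref{lem:age}. So assume that it is not, and hence that $\beta\ne0$. If $\beta$ is ample, we apply Propositions~\ref{prop:curves} and~\ref{prop:factor}. It remains to treat the case where the connected stabilizer $S_0$ of $\beta$ is nonzero.

Let $W\to A$ be the normalization of $A$ in the Galois closure of $h$, and let $\Gamma_1\subset\Gamma$ be the Galois groups of $W$ over $A$ and over $Y$. The $n$ conjugates $q_1,\dots,q_n$ of the map $q_1\colon W\to A$ send $W$ birationally onto a subvariety $\overline W\subset A^n$, and $\Gamma$ acts by permuting the coordinates. A general coset of $S_0$ is disjoint from $\beta$, so its preimage in $W$ is a union of abelian varieties. Hence $\overline W$ is covered by translates of abelian subvarieties that $q_1$ maps onto $S_0$. There are only countably many abelian subvarieties, so one of these stabilizes $\overline W$.

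Let $B$ be the connected stabilizer of $\overline W$. It is $\Gamma$-invariant, and $q_1(B)\supset S_0$. Since $q_1$ is generically finite on $\overline W$, it is finite on $B$, and so $\Gamma_1$ acts trivially on $B$. Let $\Gamma_0\supset\Gamma_1$ be the kernel of the action of $\Gamma$ on $B$, and let $X_1$ be a smooth model of $\overline W/\Gamma_0$. Then $h$ factors through $X_1$, which is Galois over $Y$. Let $A_2$ be the identity component of the kernel of $A\to\Alb(X_1)$. It has three properties.

\begin{itemize}
\item \textit{$A_2\cap S_0$ is finite.} By Poincar\'e reducibility and averaging, there is a $\Gamma$-equivariant homomorphism $A^n\to B$ that is an isogeny on $B$. Its restriction to $\overline W$ is $\Gamma_0$-invariant, so it factors through $\overline W\to A\to\Alb(X_1)$. Hence $A\to\Alb(X_1)$ is finite on $q_1(B)$. In particular, $A_2\ne A$.
\item \textit{$A_2\ne0$.} Otherwise $X_1$ would be birational to the quotient of $A$ by a finite subgroup. The group $\Gamma/\Gamma_0$ would act on this quotient biregularly, and $h$ would be a quotient map.
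\item \textit{$A_2$ is a factor of $A$.} Summing the fibers of $A\dashrightarrow X_1$ gives a homomorphism $\Alb(X_1)\to A$. Its composition with $A\to\Alb(X_1)$ is multiplication by a positive integer at most $n$. So $A_2\times\Alb(X_1)\to A$ is an isogeny of degree at most $n^{2g}$.
\end{itemize}

Let $Y'$ be a component of a general fiber of $Y\dashrightarrow\Alb(X_1)/\Gamma$. Its preimage in $A$ is a finite union of cosets $a_i+A_2$, each mapping onto $Y'$ with degree at most $n$. If one of these maps is not a terminal quotient map, the inductive hypothesis applies to $A_2$, and we are done.

Suppose that all of them are terminal quotient maps. Each coset is then finite, and unramified in codimension one, over a terminal model of $Y'$ with numerically trivial canonical class. Any two such models are isomorphic in codimension one \cite[Corollary 3.54]{KM98}. So all the extensions $\C(a_i+A_2)/\C(Y')$ are unramified at the prime divisors of each of these models. The same holds for the compositum of their conjugates, which is the function field of a component of $W$ over $Y'$. Thus the cover of $a_1+A_2$ induced by $W\to A$ is unramified in codimension one. But $A_2\not\subset S_0$, so some component of $\beta$ dominates $A/A_2$. A general coset meets this component transversally at a general point, and the induced cover is ramified there. This is a contradiction.
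\end{proof}

A terminal quotient $A_1/G$ has Kodaira dimension zero, so it is not rational. Theorem~\ref{thm:MT} therefore follows by taking $Y=\P^g$ and $n=\irr(A)\ge2$. Together with \eqref{eq:upper}, it gives Corollary~\ref{cor:main}. For the last assertion of the corollary, note that if $A$ is simple and $g\ge3$, then $\delta(A)$ is the least value of $h^0(L)$ over all polarizations $L$ on $A$.

\begin{proof}[Proof of Theorem~\ref{thm:surf}]
Let $h\colon A\dashrightarrow\P^2$ have degree $n$, and make the reduction at the start of the proof of Theorem~\ref{thm:general}. On a simple abelian surface, $\beta$ is either ample or zero. If it is ample, Propositions~\ref{prop:curves} and~\ref{prop:factor} give an isogeny of degree $\lesssim1$ from $A$ onto a principally polarized surface. Then $d\lesssim1$, which the hypothesis excludes if $C$ is large enough.

So $\beta=0$, and $h$ factors through $A\to A_1\to A_1/G$ with $G$ not terminal. An abelian surface of Picard number one has endomorphism ring $\Z$. Hence $G$ contains an involution $x\mapsto a_1-x$, and this involution lifts to $A$.
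\end{proof}

We end with a second contrast to the case of surfaces.

\begin{cor}
If $A$ is simple and $g\ge3$, then $\irr$ is unbounded on the isogeny class of $A$.
\end{cor}

\begin{proof}
Fix a nonzero $\lambda\in H_1(A,\Z)$. Since $A$ is simple, the map $\operatorname{Hom}(A,\hat A)\to H_1(\hat A,\Z)$, $\phi\mapsto\phi(\lambda)$, is injective. It remains injective modulo every large prime $p$. Let $A_p$ be the quotient of $A$ by the subgroup generated by the point $\lambda/p$. A polarization $L'$ on $A_p$ pulls back to a polarization $L$ on $A$ with $\phi_L(\lambda)\equiv0\pmod p$. Thus $p$ divides $\phi_L$, and $p\,h^0(L')=h^0(L)\ge p^g$. By Corollary~\ref{cor:main}, $\irr(A_p)\ge p^{(g-1)/C}$.
\end{proof}

\end{document}
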